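\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Lop}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\rr}{\mathfrak r}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pa}{\partial_\alpha}
\newcommand{\pt}{\partial_\tau}
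\title{The inviscid limit of the Boussinesq equations\\ near a self-similar buoyant vortex ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
Turner predicted in 1957 that the squared radius of a buoyant vortex ring grows linearly in time. We prove this law for the three-dimensional Boussinesq equations with equal viscosity and thermal diffusivity $\nu$, when the initial vorticity and temperature are concentrated on a circle. For any positive buoyancy and small $\nu$, axisymmetric solutions exist, and each of them is a Gaussian ring with Turner's radius and the Kelvin--Saffman speed. The $L^1$ error is $O(\sqrt\nu)$, uniformly for $0<t\le\exp\exp(\nu^{-p})$, for some $p>0$. The proof is a stability estimate in coordinates that follow the expansion. It combines a Clebsch-type change of unknowns, Arnold's energy, and a positive commutator.
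\end{abstract}
\tableofcontents

\section{Introduction}
A vortex ring whose core is lighter than the ambient fluid widens as it rises. Turner \cite{Tu57} observed that buoyancy adds impulse to the ring at a constant rate, and leaves its circulation unchanged as long as the light fluid stays in the core. For a thin ring with circulation $\Gamma$ and total buoyancy $B$, the radius should therefore obey
\begin{equation}\label{eq:Turner}
 R(t)^2=R_0^2+\frac{Bt}{\pi\Gamma},
\end{equation}
and the ring should approach a self-similar motion along a cone. This law is a basic ingredient of the theory of thermals in atmospheric convection (see \cite{Mo60,CL18,LJ19,MJL20}). Its derivation takes for granted that the core stays thin and keeps its heat. On the rigorous side, the axisymmetric Boussinesq system without swirl is globally well posed for smooth data \cite{HR10} and for measure data with small atomic part \cite{HHZ21}. The smallness condition excludes filaments at high Reynolds number.

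Rings without buoyancy were treated by Gallay and \v Sver\'ak \cite{GS19,GS24b}. For the Navier--Stokes solution issued from a circular filament with $\Gamma=R_0=1$, they find a center $(\bar r(t),\bar z(t))$, moving at the Kelvin--Saffman speed \cite{Sa70}, such that
\begin{equation}\label{eq:GS}
 \iint\Bigl|\omega-\frac1{4\pi\nu t}e^{-\frac{(r-\bar r)^2+(z-\bar z)^2}{4\nu t}}\Bigr|\dd r\dd z\le C\sqrt{\nu t},\qquad 0<t\le\nu^{-\sigma},
\end{equation}
for a small $\sigma>0$. The core of such a ring becomes as large as its radius at $t\sim\nu^{-1}$. Planar analogues of \eqref{eq:GS} are known for point vortices on fixed intervals \cite{Ga11}, for a dipole almost up to the diffusive time \cite{DoGa24}, for a collapsing triple almost up to the collision \cite{Ng26}, and for an expanding triple up to $t=\exp(\nu^{-p})$ \cite{DT26}. In all these problems the vorticity is the only transported scalar. To our knowledge, no estimate of this kind is available for a buoyant ring, even on a fixed time interval. The obstacle is that temperature gradients create vorticity at a rate that is singular as $\nu\to0$, while the energy--Casimir functional of the coupled system is indefinite (compare \cite{AHMR86}).

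Here we prove \eqref{eq:Turner} in the inviscid limit, with no smallness assumption on the buoyancy. Since the radius grows as fast as the core, the ring stays thin far beyond the diffusive time. We follow it up to times that are doubly exponential in a power of the Reynolds number. We assume that the Prandtl number is one, and we consider only axisymmetric solutions without swirl.

\subsection{Setting and main results}
The Boussinesq equations in $\R^3$ are
\begin{equation}\label{eq:B}
 \partial_tu+u\cdot\nabla u+\nabla\Pi=\nu\Delta u+\theta e_z,\qquad\nabla\cdot u=0,\qquad
 \partial_t\theta+u\cdot\nabla\theta=\nu\Delta\theta.
\end{equation}
All solutions are axisymmetric, with $u=u_re_r+u_ze_z$. We set $\omega=\partial_zu_r-\partial_ru_z$, $\zeta=\omega/r$, and $\mathrm dm=r\dd r\dd z$. We choose units in which $\Gamma=R_0=1$. Then $\nu$ is the inverse Reynolds number, and the only other parameter is $b=B/(2\pi\Gamma^2)>0$. Let $D_s$ be the disc of radius $s$ centered at $(1,0)$ in the half-plane of the variables $(r,z)$.

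\begin{definition}\label{def:filament}
A filament solution is a solution of \eqref{eq:B} that belongs to $C((0,\infty);H^k)$ for all $k$ and satisfies
\begin{equation}\label{eq:class}
 \limsup_{t\to0}\Bigl(\int(|\zeta|+|\theta|)\dd m+\sqrt t\,\|u\|_{L^\infty(D_{1/2})}\Bigr)<\infty
\end{equation}
and, as $t\to0$, for every $s>0$,
\begin{equation}\label{eq:data}
 \int\zeta\dd m\to1,\qquad\int\theta\dd m\to b,\qquad\int_{D_s^c}(|\zeta|+|\theta|)\dd m\to0.
\end{equation}
\end{definition}

We define the radius, the core size, and the aspect ratio by
\begin{equation}\label{eq:Ra}
 R(t)^2=1+2bt,\qquad a(t)^2=\frac\nu{R(t)}\int_0^tR(t')\dd t',\qquad
 \eps(t)^2=\frac{a^2}{R^2}=\frac\nu{3b}\bigl(1-R^{-3}\bigr).
\end{equation}
The formula for $a$ is the classical law for a stretched viscous core \cite{CT78}. Note that $a^2\simeq\nu t$, and that $\eps$ increases to the small limit $\sqrt{\nu/(3b)}$.

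\begin{theorem}\label{thm:main}
For every $b>0$ there are $p,\nu_b,C>0$ such that the following holds for $0<\nu\le\nu_b$. A filament solution exists. Moreover, there is a function $Z^\nu$, with $Z^\nu(0)=0$, such that every filament solution satisfies
\begin{equation}\label{eq:main}
 \iint\Bigl(|\omega-\mathsf g|+\Bigl|\frac{r\theta}b-\mathsf g\Bigr|\Bigr)\dd r\dd z\le C\eps(t),\qquad
 \mathsf g=\frac1{4\pi a^2}e^{-\frac{(r-R)^2+(z-Z^\nu)^2}{4a^2}},
\end{equation}
for $0<t\le T_\nu=\exp\exp(\nu^{-p})$.
\end{theorem}

The second theorem gives the speed of the ring and the slope of its cone. We write $\gamma_E$ for Euler's constant.

\begin{theorem}\label{thm:speed}
The function $Z^\nu$ can be chosen so that, for all $t>0$,
\begin{equation}\label{eq:speed}
 \Bigl|\frac{\mathrm dZ^\nu}{\mathrm dt}-\frac1{4\pi R}\Bigl(\log\frac Ra+\frac{\log8+\gamma_E-1}2\Bigr)\Bigr|\le\frac{C\nu|\log\nu|^C}R.
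\end{equation}
Equivalently,
\begin{equation}\label{eq:cone}
 \frac{\mathrm dZ^\nu}{\mathrm dR}=\frac1{8\pi b}\Bigl(\log\frac{24b}{\nu(1-R^{-3})}+\gamma_E-1\Bigr)+O(\nu|\log\nu|^C).
\end{equation}
\end{theorem}

The reciprocal of \eqref{eq:cone} is the spreading rate of the ring. If $Z^\nu$ is replaced by the integral of the explicit speed in \eqref{eq:speed}, then \eqref{eq:main} holds with an extra factor $|\log\nu|^C$. We do not prove that the filament solution is unique. The equality of the two diffusivities is used in an essential way, in particular in \eqref{eq:mu} and Proposition~\ref{prop:system}, and other Prandtl numbers remain open.

\subsection{Idea of the proof}
\paragraph{Ring coordinates.}
We rescale the core in the variables $(r^2/2,z)$, in which the flow preserves area. As in the planar problems \cite{DT26,Ng26}, following the self-similar motion turns the inviscid limit into a long-time stability problem. In the logarithmic time $\tau$, diffusion has size one, rotation has size $\nu^{-1}$, and buoyancy has size $b\eps/\nu\sim\nu^{-1/2}$. In Section~\ref{sec:approx} we construct an approximate solution in powers of $\sqrt\nu$, along the lines of \cite{Ga11,GS24b,DoGa24}.

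\paragraph{The buoyancy term.}
Let $f$ and $g$ be the remainders in the vorticity and the temperature. The equation for $f$ contains a derivative of $g$ with a coefficient of size $\nu^{-1/2}$, which diffusion cannot absorb. In Section~\ref{sec:variables} we make the streamlines circular and set $q=f-\{\mathsf c,g\}$, for a potential $\mathsf c$ whose derivative along the flow is the oscillating part of the height. This is a linear version of the Clebsch representation \cite{SW68}. To leading order, $q$ solves the linearized vorticity equation without buoyancy, and $\sigma=g-q$ is a passive scalar. They are still coupled with strength $\nu^{-1/2}$, but now only through the stream function.

\paragraph{Adapted energy.}
We estimate $q$ by Arnold's energy, using the coercivity results of \cite{GS24a}. For $\sigma$ we use a multiplier whose commutator with the differential rotation has a sign. It is modeled on the Howland--Kato commutator \cite{Ka91}, and plays the role of the ghost weights used for shear flows \cite{Zi17}. It damps a weak seminorm of $\sigma$ at the rate $\nu^{-1}$, which reduces the coupling to a term of size one. A second change of unknown removes the radial part of that term. Its nonradial part is removed by averaging over the fast rotation, in the spirit of \cite{CKRZ08}.

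\paragraph{Long times.}
The resulting estimate is uniform in $\tau$. We apply it to an inner problem posed on the whole plane, as in gluing constructions \cite{DDMW20}. Only the leakage of vorticity and heat from the core accumulates. Its rate is exponentially small and $\tau\sim\log t$, which explains the form of $T_\nu$.

\paragraph{Notation.}
We fix $b>0$. Constants depend only on $b$ unless we say otherwise, and $o(1)$ denotes a quantity that tends to zero with $\nu$, uniformly in everything else. The notation $O(\eps^\infty)$ means $O(\eps^n)$ for every $n$. For $\xi\in\R^2$ we use polar coordinates $(\rho,\alpha)$, and $\av\xi=(1+\rho^2)^{1/2}$. The angular mean of $f$ is $f^\circ$, and $f^{\ne}=f-f^\circ$. We set $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$. For radial $F$ we write $\widehat F=\rho^{-1}\partial_\rho F$, so that $\{F,f\}=\widehat F\pa f$. Finally, $\Delta^{-1}$ is convolution with $\frac1{2\pi}\log|\xi|$.

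\section{The Gaussian vortex and its linearized dynamics}\label{sec:Gaussian}
We set
\[
 G=\frac1{4\pi}e^{-\rho^2/4},\qquad\phi_G=\Delta^{-1}G,\qquad
 \Omega=\widehat{\phi_G}=\frac{1-e^{-\rho^2/4}}{2\pi\rho^2},\qquad A=\frac{2\Omega}G,
\]
\[
 \Lop f=\Delta f+\tfrac12\xi\cdot\nabla f+f,\qquad
 \Lambda f=\{\phi_G,f\}+\{\Delta^{-1}f,G\}=\tfrac12G\,\pa(Af+\Delta^{-1}f).
\]
Let $H=L^2(A\dd\xi)$, with norm $\|\cdot\|$ and scalar product $\av{\cdot,\cdot}$. We also use the norms
\begin{gather*}
 \|f\|_V=\|\nabla f\|+\|\av\xi f\|,\qquad\|\psi\|_\dagger=\|\psi/A\|_V,\\
 \|F\|_{V'}=\sup_{\|\psi\|_\dagger\le1}\int\psi F,\qquad
 \|\psi\|_W=\sum_{j\le2}\|e^{-\rho}\nabla^j\psi\|_{L^2}.
\end{gather*}
The embedding $V\subset H$ is compact, and $\Lop:V\to V'$ is bounded. Since $A\simeq\av\xi^{-2}e^{\rho^2/4}$, interior elliptic regularity gives, for each fixed $n$,
\begin{equation}\label{eq:W}
 \|\Delta^{-1}f\|_W\lesssim\|f\|,\qquad
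 \|\av\xi^n\psi\|_\dagger+\|\av\xi^n\nabla\psi\|_\dagger\lesssim\|\psi\|_W.
\end{equation}
Arnold's form is $J(f,g)=\int(Af+\Delta^{-1}f)g$. It is symmetric, and $J(\partial_jG,\cdot)=0$.

\begin{proposition}\label{prop:coercive}
If $f\in V$ and $\int f=0$, then
\begin{gather}
 J(f,f)\ge c\|f\|^2-C\Bigl|\int\xi f\Bigr|^2,\qquad
 -J(f,\Lop f)\ge c\|f\|_V^2-C\Bigl|\int\xi f\Bigr|^2,\label{eq:coercive}\\
 -\av{f,\Lop f}\ge c\|f\|_V^2.\label{eq:passive}
\end{gather}
\end{proposition}
\begin{proof}
Gallay and \v Sver\'ak \cite[Section~2 and Theorem~4.2]{GS24a} prove that $J(f_1,f_1)\ge c\|f_1\|^2$ and $-J(f_1,\Lop f_1)\ge c\|f_1\|^2$ whenever $\int f_1=0$ and $\int f_1\xi/\rho=0$. Write $f=f_1+v\cdot\nabla G$ with such an $f_1$. Since $\Lop\nabla G=-\frac12\nabla G$, both forms take the same value at $f$ and at $f_1$. Also $|v|\lesssim\|f_1\|+|\int\xi f|$ and $|v|\lesssim\|f_1\|+\|f\|_{L^2}$. Integration by parts and $\int f=0$ give $\int\Delta^{-1}f\,\Lop f=\|f\|_{L^2}^2$, so that
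\[
 -\av{f,\Lop f}=-J(f,\Lop f)+\|f\|_{L^2}^2.
\]
This proves all three bounds with $\|f\|$ in place of $\|f\|_V$. To conclude, we combine them with the inequality, valid for all $f\in V$,
\begin{equation}\label{eq:Garding}
 -\av{f,\Lop f}=\int|\nabla(\sqrt Af)|^2+\frac{\xi\cdot\nabla\log A-|\nabla\log A|^2-2}4\,Af^2\ge c\|f\|_V^2-C\|f\|^2.
\end{equation}
Here we used $\rho/4\le\partial_\rho\log A\le\rho/2$.
\end{proof}

\subsection{A positive commutator}
\begin{lemma}\label{lem:M}
There are a self-adjoint operator $M$ on $H$, of norm at most $\frac12$ and bounded on $V$, and a seminorm $[\,\cdot\,]$ on $V$, such that for $f\in V$ with $\int f=0$,
\begin{gather}
 \av{(1+M)f,\Lop f}\le-c\|f\|_V^2,\qquad\av{(1+M)f,\Omega\pa f}=-[f]^2,\label{eq:M1}\\
 |\av{f,\pa N}|+|\av{Mf,\pa N}|\lesssim[f]\,\|\av\xi^2N\|_V.\label{eq:M2}
\end{gather}
\end{lemma}
\begin{proof}
Define $s\in\R$ by $\Omega=(1-\tanh s)/(16\pi)$. Thus $e^{2s}=x/(1-e^{-x})-1$ with $x=\rho^2/4$. We have $\rho\simeq\mathrm d\rho/\mathrm ds\simeq e^s$ and $|\mathrm d^2\rho/\mathrm ds^2|\lesssim e^s$. The map $f\mapsto\tilde f=(A\rho\dd\rho/\mathrm ds)^{1/2}f$ is unitary from $H$ to $L^2(\mathrm ds\dd\alpha)$. If $f^\circ=0$, Poincar\'e's inequality in $\alpha$ gives
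\begin{equation}\label{eq:cylinder}
 \|\av\xi^nf\|_V\simeq\|(1+e^s)^ne^{-s}\nabla_{s,\alpha}\tilde f\|_{L^2}+\|(1+e^s)^{n+1}\tilde f\|_{L^2}.
\end{equation}

Let $M_0$ vanish on radial functions, and let it act on the coefficient $\tilde f_m(s)$ of $e^{im\alpha}$, $m\ne0$, by convolution with
\[
 i\operatorname{sgn}(m)\,\mathrm{p.v.}\,\frac{e^{-3|m||s|}}{\sinh s}.
\]
This operator is real and symmetric, and commutes with $\partial_s$ and $\pa$. For $|j|\le3$, the functions $e^{js}e^{-3|m||s|}/\sinh s$ and $e^{-3|m||s|}/s$ differ by a function that is bounded in $L^1$, uniformly in $m$. The second one has Fourier transform $-2i\arctan(k/(3|m|))$. Hence $M_0$ is bounded on $L^2(e^{2js}\dd s\dd\alpha)$ for $|j|\le3$. By \eqref{eq:cylinder}, it is bounded on $H$, $V$, and $\av\xi^{-2}V$.

Since $\tanh s-\tanh s'=\sinh(s-s')/(\cosh s\cosh s')$, the commutator $[M_0,\Omega\pa]$ acts on mode $m$ with kernel
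\[
 -\frac{|m|\,e^{-3|m||s-s'|}}{16\pi\cosh s\cosh s'}.
\]
Writing $\mathcal F$ for the Fourier transform in $s$, we obtain
\[
 \av{M_0f,\Omega\pa f}=-c\sum_{m\ne0}\int_\R\frac{m^2}{9m^2+k^2}\Bigl|\mathcal F\Bigl(\frac{\tilde f_m}{\cosh s}\Bigr)(k)\Bigr|^2\dd k.
\]
We take $M=c_0M_0$ with $c_0>0$ small. Then \eqref{eq:passive} gives the first part of \eqref{eq:M1}, and the second part defines $[f]$. By Plancherel's identity and \eqref{eq:cylinder},
\[
 |\av{f,\pa N}|\lesssim[f]\,\|\nabla_{s,\alpha}(\tilde N^{\ne}\cosh s)\|_{L^2}\lesssim[f]\,\|\av\xi^2N\|_V.
\]
Applying this bound also to $MN$ proves \eqref{eq:M2}.
\end{proof}

\subsection{Averaging of the nonradial modes}
\begin{lemma}\label{lem:average}
For every $\eta_0>0$ there is a bounded quadratic form $\mathcal Q$ on $H$ whose derivative satisfies $|\mathcal Q'(f)F|\le C_{\eta_0}\|f\|\|F\|_{V'}$ and
\[
 \mathcal Q'(f)\Lambda f\le-\|f^{\ne}\|^2+\eta_0\|f\|_V^2+C\Bigl|\int\xi f\Bigr|^2,\qquad f\in V.
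\]
\end{lemma}
\begin{proof}
Let $H_c=\{f\in H:f^\circ=0,\ \int\xi f=0\}$. By \eqref{eq:coercive}, $J$ is an equivalent scalar product on $H_c$. On the subspace of modes $\pm m$ in $H_c$, the operator $\Lambda$ is skew-adjoint for $J$, and bounded for the norms of $H$ and $V$.

We first check that it has no eigenvalue. Suppose that $f(\rho)e^{im\alpha}$ is an eigenfunction with eigenvalue $imc$, $c\in\R$, and stream function $\psi(\rho)e^{im\alpha}$. With $v=\rho(\Omega-c)$, we have $vf=G'\psi$ and $v''+v'/\rho-v/\rho^2=G'$. Hence $y=\psi/v$ solves
\[
 (\rho v^2y')'=(m^2-1)v^2y/\rho.
\]
The function $v$ has at most one positive zero. This zero is simple, and the $C^1$ function $\psi$ vanishes there because $f\in L^2$. So $y$ is continuous at that point, and $\rho v^2y'$ vanishes. Moreover, $\psi$ and $\rho\psi'$ tend to zero at $0$ and $\infty$, where $\rho v'/v$ stays bounded. Multiplying by $\bar y$ and integrating, we find no boundary terms. Thus $y$ is constant, and zero unless $|m|=1$. If $|m|=1$, then $f$ is a multiple of $G'$, and the moment condition gives $f=0$.

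Choose a $J$-orthonormal basis $(e_j)$ of $H_c$, each $e_j$ lying in $V$ and in a single pair of modes. We have $J(f,e_j)=J(f_c,e_j)$, where $f_c=f^{\ne}+(\int\xi f)\cdot\nabla G\in H_c$. Since $V\subset H$ is compact, there is $n$ such that
\[
 \|f^{\ne}\|^2\le C_0\sum_{j\le n}J(f,e_j)^2+\frac{\eta_0}2\|f\|_V^2+C\Bigl|\int\xi f\Bigr|^2.
\]
Set $\mathcal Q(f)=C_0\sum_{j\le n}\int_0^T(1-s/T)J(f,e^{-s\Lambda}e_j)^2\dd s$. The bound on $\mathcal Q'$ follows from \eqref{eq:W}. An integration by parts in $s$ gives
\[
 \mathcal Q'(f)\Lambda f=-C_0\sum_{j\le n}J(f,e_j)^2+\frac{C_0}T\sum_{j\le n}\int_0^TJ(f,e^{-s\Lambda}e_j)^2\dd s.
\]
The $j$th time average is a quadratic form in $f_c$ with squared Hilbert--Schmidt norm $T^{-2}\int_0^T\!\int_0^TJ(e^{-s\Lambda}e_j,e^{-s'\Lambda}e_j)^2\dd s\dd s'$. This tends to zero as $T\to\infty$ by Wiener's theorem, because the spectral measure of $e_j$ has no atoms. It remains to take $T$ large.
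\end{proof}

\section{Ring coordinates and reduction}\label{sec:coordinates}
\subsection{The axisymmetric equations}
The vorticity equation is $\partial_t\zeta+u\cdot\nabla\zeta=\nu(\Delta+\frac2r\partial_r)\zeta-\frac1r\partial_r\theta$. As observed in \cite{HR10}, it follows that
\begin{equation}\label{eq:mu}
 \partial_t\mu+u\cdot\nabla\mu=\nu\Bigl(\Delta+\frac2r\partial_r\Bigr)\mu,\qquad\mu=\zeta-\frac\theta{2\nu}.
\end{equation}
The term $\frac2r\partial_r$ has a favorable sign in every $L^n(\R^3)$ estimate. Thus, for $F=\theta$ or $F=\mu$, the norms $\|F\|_{L^1}$ and $\|F\|_{L^\infty}$ do not increase, and Nash's argument gives (see \cite{FS15})
\begin{equation}\label{eq:Nash}
 \|F(t)\|_{L^\infty}\le C(\nu(t-t'))^{-3/2}\|F(t')\|_{L^1},\qquad t>t',
\end{equation}
with an absolute constant. The velocity is $(u_r,u_z)=r^{-1}(-\partial_z\psi,\partial_r\psi)$, where, with $x=(r,z)$,
\[
 \psi(x)=\int\mathsf K(x,x')\zeta(x')\dd m',\qquad
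 \mathsf K=\frac{\sqrt{rr'}}{2\pi}\mathsf F\Bigl(\frac{|x-x'|^2}{rr'}\Bigr),\qquad
 \mathsf F(s)=\int_0^\pi\frac{\cos y\dd y}{\sqrt{2-2\cos y+s}}.
\]
We use two classical properties of this elliptic integral (see \cite{FS15,GS24b}). Near zero, $\mathsf F=\mathsf F_2-\frac12\mathsf F_1\log s$ with $\mathsf F_1,\mathsf F_2$ analytic, $\mathsf F_1(0)=1$, and $\mathsf F_2(0)=\log8-2$. At infinity, $|\mathsf F|+s|\mathsf F'|\lesssim s^{-3/2}$. In particular,
\begin{equation}\label{eq:Green}
 |\mathsf K|+|\nabla_x\mathsf K|\lesssim1+|x-x'|^{-1}\qquad\text{for }\tfrac12\le r\le\tfrac32\text{ and all }x'.
\end{equation}

\subsection{The profiles and their equations}
Given a height $Z(t)$, we define
\begin{equation}\label{eq:variables}
 \begin{gathered}
 \tau=\log\int_0^tR\dd t',\qquad\xi_1=\frac{r^2-R^2}{2Ra},\qquad\xi_2=\frac{z-Z}a,\\
 \zeta=\frac{w(\tau,\xi)}{Ra^2},\qquad\theta=\frac{b\,\vt(\tau,\xi)}{Ra^2}.
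 \end{gathered}
\end{equation}
Then $w\dd\xi=\zeta\dd m$ and $b\,\vt\dd\xi=\theta\dd m$. The profiles are defined for $1+2\eps\xi_1>0$, and we extend them by zero in Lebesgue norms. We write
\[
 h=\sqrt\nu,\qquad\eps=h\kappa(\tau),\qquad\kappa^2=\frac{e^\tau}{1+3be^\tau},\qquad
 K_\eps(\xi,\xi')=-\frac{\mathsf K(x,x')}R+\frac{\log(8/\eps)-2}{2\pi}.
\]
The kernel $K_\eps$ is symmetric, and depends on $\xi_2,\xi_2'$ only through their difference.

\begin{lemma}\label{lem:profile}
Let $\phi=\int K_\eps(\cdot,\xi')w(\xi')\dd\xi'$, $U=a\dd Z/\mathrm dt$, and
\begin{equation}\label{eq:Phi}
 \Phi=\phi+U\xi_1-b\eps\xi_2-\tfrac12b\eps^2\xi_1\xi_2,\qquad\mathcal A_0=\Lop+2\eps\partial_1\xi_1\partial_1.
\end{equation}
Then $\partial_1^2\phi+(1+2\eps\xi_1)^{-1}\partial_2^2\phi=w$, and
\begin{equation}\label{eq:profile}
 \begin{aligned}
 \pt w&=(\mathcal A_0+2\eps\partial_1)w+\nu^{-1}\bigl(\{\Phi,w\}+\{b\eps\xi_2,\vt\}\bigr),\\
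 \pt\vt&=\mathcal A_0\vt+\nu^{-1}\{\Phi,\vt\}.
 \end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
With $y=r^2/2$ we have $u\cdot\nabla=\partial_y\psi\,\partial_z-\partial_z\psi\,\partial_y$, $\Delta=\partial_y2y\partial_y+\partial_z^2$, and $-\zeta=\partial_y^2\psi+(2y)^{-1}\partial_z^2\psi$. Also $2y=R^2(1+2\eps\xi_1)$, and $\psi=-R\phi$ up to a function of time. From \eqref{eq:Ra},
\begin{equation}\label{eq:rates}
 \frac{\mathrm d\tau}{\mathrm dt}=\frac\nu{a^2},\qquad\pt\log(Ra)=\frac{1+b\kappa^2}2,\qquad\pt\log a=\frac{1-b\kappa^2}2\ge\frac13.
\end{equation}
The lemma follows from the chain rule. The term $-b\eps\xi_2$ in $\Phi$ comes from $\frac{\mathrm d}{\mathrm dt}R^2/2=b$.
\end{proof}

Turner's law enters through the following computation. Suppose that $w$ and $\vt$ are localized and have unit mass, and that $U=-\int w\,\partial_1\phi$. The symmetries of $K_\eps$ give $\int w\,\partial_2\phi=0$. Integrating by parts, we find that the right-hand side of the equation for $w$ has first moments
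\begin{equation}\label{eq:moment}
 c_j\int\xi_jw,\qquad c_1=-\frac{1+b\kappa^2}2,\qquad c_2=-\frac{1-b\kappa^2}2.
\end{equation}
For $j=1$, the contributions $-b\eps\nu^{-1}\int w$ and $b\eps\nu^{-1}\int\vt$ have cancelled. Note that $c_j\le-\frac13$.

We now introduce the cutoffs
\[
 \ell=\eps^{-\delta},\qquad\chi=\chi_0(\rho/\ell),\qquad\tilde\chi=\chi_0(\rho/(2\ell)),
\]
where $\chi_0$ is smooth, equal to one on $[0,1]$, and zero on $[2,\infty)$. Finitely many factors $\eps\ell^C$ will occur, with exponents $C$ independent of $\delta$. We fix $\delta>0$ so small that all of them are at most $\eps^{1/2}$, and we set $p=\delta/2$. We shall often use $\eps\lesssim h$ and $|\log\nu|+|\log\eps|\lesssim\ell$.

\begin{lemma}\label{lem:kernel}
Let $d=\xi-\xi'$ and $N\ge0$. For $|\xi|,|\xi'|\le8\ell$,
\[
 K_\eps=\frac{\log|d|}{2\pi}+\sum_{n=1}^N\eps^nK_n+O\bigl(\eps^{N+1}|\log\eps|(\av\xi+\av{\xi'})^{N+2}(1+|d|^{-1})\bigr).
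\]
The remainder obeys the same bound after one derivative $\nabla_\xi$, $\nabla_{\xi'}$, or $\eps\partial_\eps$. Here $K_n=p_n\log(\eps|d|)+\tilde p_n$, where $p_n,\tilde p_n$ are homogeneous polynomials of degree $n$ in $(\xi,\xi')$, and the coefficients of $\tilde p_n$ are polynomials in $d_1^2/|d|^2$. In particular,
\begin{equation}\label{eq:K1}
 K_1=\frac{\xi_1+\xi_1'}{4\pi}\Bigl(\log\frac{\eps|d|}8+1-\frac{d_1^2}{|d|^2}\Bigr).
\end{equation}
For $|\xi|\le8\ell$ and all $\xi'$, we have $|K_\eps|+|\nabla_\xi K_\eps|\lesssim\eps^{-1}(1+|d|^{-1})$.
\end{lemma}
\begin{proof}
Put $\varrho=r/R=\sqrt{1+2\eps\xi_1}$, and similarly $\varrho'$. The argument of $\mathsf F$ is
\[
 s=\frac{\eps^2|d|^2}{\varrho\varrho'}\Bigl(1+\Bigl(\frac4{(\varrho+\varrho')^2}-1\Bigr)\frac{d_1^2}{|d|^2}\Bigr).
\]
Thus $\mathsf K/R=a_1(\eps\xi,\eps\xi')\log(\eps|d|)+a_2(\eps\xi,\eps\xi',d_1^2/|d|^2)$ with $a_1,a_2$ analytic. We apply Taylor's formula in $(\eps\xi,\eps\xi')$. The last bound is \eqref{eq:Green} after rescaling by $R$.
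\end{proof}

\subsection{Reduction to a stability estimate}
Most of the paper is devoted to the following statement.

\begin{proposition}\label{prop:stability}
For small $\nu$ there is a function $Z^\nu$, satisfying $Z^\nu(0)=0$ and \eqref{eq:speed}, with the following property. Let $0<t_*\le1$, and let $(u,\theta)\in C([t_*,\infty);H^k)$, for all $k$, be a solution of \eqref{eq:B} with
\begin{equation}\label{eq:apriori}
 \|\theta\|_{L^1}+\|\mu\|_{L^1}+(\nu t)^{3/2}\bigl(\|\theta\|_{L^\infty}+\|\mu\|_{L^\infty}\bigr)\le\nu^{-2},\qquad t\ge t_*.
\end{equation}
Let $w,\vt$ be its profiles for $Z=Z^\nu$. Assume that there are smooth $w_*,\vt_*\in V$ of unit mass such that, at $\tau_*=\tau(t_*)$,
\begin{equation}\label{eq:start}
 \|w-\chi w_*\|_{L^1}+\|\vt-\chi\vt_*\|_{L^1}\le e^{-\ell},\qquad
 \eta:=\eps+\|w_*-G\|_V+\|\vt_*-G\|_V\le\nu^8.
\end{equation}
Then, for $t_*\le t\le T_\nu$,
\begin{equation}\label{eq:stability}
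 \|w-G\|_{L^1}+\|\vt-G\|_{L^1}\lesssim\eps+\nu^{-2}\eta,\qquad\|w\|_{L^3}\lesssim1.
\end{equation}
\end{proposition}

To apply it to filament solutions, we use the blow-up argument of \cite{GS19}.

\begin{lemma}\label{lem:initial}
Let $\nu$ be small, and let $Z^\nu$ satisfy $Z^\nu(0)=0$ and \eqref{eq:speed}. Every filament solution satisfies \eqref{eq:apriori} and \eqref{eq:start} for all sufficiently small $t_*$, with $\eta\to0$ as $t_*\to0$.
\end{lemma}
\begin{proof}
In this proof, constants may depend on $\nu$ and on the solution. Let $\mathsf n$ be smooth, with $0\le\mathsf n'\le1$, equal to the identity on $[0,\frac14]$, and constant on $[\frac12,\infty)$. For small $t_1$, set $\varpi=\mathsf n(\sqrt{(r-1)^2+z^2+t_1})$. Then $|\nabla\varpi|\le1$, $|\nabla^2\varpi|\le Ct_1^{-1/2}$, and $\varpi$ is constant outside $D_{1/2}$. For $F\in\{\theta,\mu\}$, $k>0$, and $t\le t_1$, Kato's inequality and \eqref{eq:class} give
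\[
 \frac{\mathrm d}{\mathrm dt}\int|F|e^{k\varpi}\dd m\le(\nu k^2+Ckt^{-1/2})\int|F|e^{k\varpi}\dd m.
\]
By \eqref{eq:class} and \eqref{eq:data}, the upper limit of the integral as $t\to0$ is at most $Ce^{k\sqrt{t_1}}$. We integrate up to $t_1$, take $k=s/(2\nu t_1)$, and rename $t_1$ as $t$. This yields
\begin{equation}\label{eq:tail}
 \int_{D_s^c}|F(t)|\dd m\le Ce^{-s^2/(5\nu t)},\qquad0\le s\le\tfrac14.
\end{equation}
Next we test the equations against a cutoff that equals one on $D_{1/4}$ and is supported in $D_{1/2}$. Using \eqref{eq:data} and \eqref{eq:tail}, we see that $\int w$ and $\int\vt$ are $1+O(e^{-c/t})$.

As $t\to0$, we have $a^2/(\nu t)\to1$ and $|R-1|+|Z^\nu|=o(\sqrt t)$. In $D_{1/2}$, the drift in the equations for $\theta$ and $\mu$ is $O(t^{-1/2})$. Interior parabolic estimates at the scale $\sqrt t$, together with \eqref{eq:tail}, bound the $C^{1,1/2}$ norms of $w$ and $\vt$ on the unit disc around $\xi$ by $Ce^{-|\xi|^2/6}$, for $|\xi|\le8\ell$. Hence $\tilde\chi w$ and $\tilde\chi\vt$ are precompact in $V$ as $\tau\to-\infty$. By Lemma~\ref{lem:kernel} and \eqref{eq:tail}, any limit of their time translates is bounded in $L^2(G^{-1})$, has unit masses, and solves
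\[
 \pt w=\Lop w+\nu^{-1}\{\Delta^{-1}w,w\},\qquad\pt\vt=\Lop\vt+\nu^{-1}\{\Delta^{-1}w,\vt\},\qquad\tau\in\R.
\]
Gallay and Wayne \cite[Section~3]{GW05} prove that a solution of the first equation that is defined for all $\tau$ and bounded in $L^2(\av\xi^{2n})$, $n>1$, is a multiple of $G$. So $w=G$. Then $\|\vt-G\|_{L^2(G^{-1})}$ decays at rate $\frac12$ by the Gaussian Poincar\'e inequality, and it vanishes because it is bounded on $\R$. Thus $\tilde\chi w$ and $\tilde\chi\vt$ converge to $G$ in $V$.

We take $w_*=\tilde\chi w+(1-\int\tilde\chi w)G$ at $\tau_*$, and define $\vt_*$ in the same way. Then $\eta\to0$, and \eqref{eq:start} follows from \eqref{eq:tail}. Finally, we have shown that $\int|\zeta|\dd m\to1$ and $\int|\theta|\dd m\to b$. Hence $\int|\mu|\dd m\le1+b/(2\nu)$ and $\int|\theta|\dd m\le b$ for all $t$, and \eqref{eq:Nash} gives \eqref{eq:apriori}.
\end{proof}

\section{Approximate solutions and the remainder equation}\label{sec:approx}
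We cut off the coefficients of \eqref{eq:profile}. Set $\mathcal A=\Lop+2\eps\partial_1\tilde\chi\xi_1\partial_1$ and $\Upsilon=b\eps\chi\xi_2$. For a given stream function $\Phi$, the \emph{inner system} on $\R^2$ is
\begin{equation}\label{eq:inner}
 \pt w=(\mathcal A+2\eps\partial_1)w+\nu^{-1}\bigl(\{\Phi,w\}+\{\Upsilon,\vt\}\bigr),\qquad
 \pt\vt=\mathcal A\vt+\nu^{-1}\{\Phi,\vt\}.
\end{equation}
For $f\in H$ we define
\begin{gather*}
 \phi[f]=\int K_\eps(\cdot,\xi')(\chi f)(\xi')\dd\xi',\qquad U[f]=-\int\chi f\,\partial_1\phi[f],\\
 \Phi[f]=\phi_G+\chi\bigl(\phi[f]-\phi_G+U[f]\xi_1-b\eps\xi_2-\tfrac12b\eps^2\xi_1\xi_2\bigr).
\end{gather*}
The planar part of the kernel does not contribute to $U[f]$, because
\begin{equation}\label{eq:U}
 U[f]=-\frac12\iint(\partial_{\xi_1}+\partial_{\xi_1'})K_\eps(\xi,\xi')\,(\chi f)(\xi)\,(\chi f)(\xi')\dd\xi\dd\xi'.
\end{equation}
Let $\cO$ be the algebra of polynomials in $L=\log h$ whose coefficients are smooth functions of $(\tau,\xi)\in\R\times\R^2$, each derivative being bounded by a polynomial in $\xi$, uniformly in $\tau$. It contains $\kappa$, $\pt\kappa/\kappa$, $\kappa\log\kappa$, and $1/\Omega$.

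\begin{theorem}\label{thm:approx}
There are $w_n,\vt_n\in\kappa G\cO$ and $\Phi_n\in\kappa\cO$, $n\ge1$, of parity $(-1)^n$ in $\xi$ and independent of $L$ when $n=1$, with $\int w_n=\int\vt_n=0$ and $\int\xi w_n=0$, such that
\[
 \bar w=G+\sum_{n=1}^{20}h^nw_n,\qquad\bar\vt=G+\sum_{n=1}^{20}h^n\vt_n,\qquad\bar\Phi=\Phi[\bar w]
\]
solve \eqref{eq:inner} up to errors of size $O(\nu^8\eps)$ in $H$. Moreover,
\begin{gather}
 \Bigl|\nabla^j\Bigl(\bar\Phi-\phi_G-\chi\sum_{n=1}^{20}h^n\Phi_n\Bigr)\Bigr|\lesssim\nu^9\eps\av\xi^C,\qquad j=0,1,\label{eq:Phibar}\\
 U[\bar w]=\frac\eps{4\pi}\Bigl(\log\frac1\eps+\frac{\log8+\gamma_E-1}2\Bigr)+O(\nu\eps|\log\nu|^C).\label{eq:Ubar}
\end{gather}
\end{theorem}

\subsection{Construction of the profiles}
On functions with zero angular mean, $\pa^{-1}f(\rho,\alpha)=\frac1{2\pi}\int_0^{2\pi}s\,f(\rho,\alpha+s)\dd s$. This operator preserves $\cO$ and $G\cO$.

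\begin{lemma}\label{lem:inverse}
Let $f\in\kappa G\cO$.
\begin{enumerate}
\item[(i)] If $f^\circ=0$ and $\int\xi f=0$, there is a unique $w\in\kappa G\cO$ with $\Lambda w=f$, $w^\circ=0$, and $\int\xi w=0$.
\item[(ii)] If $f$ is radial with zero mass, then $w(\tau)=\int_0^\infty e^{s\Lop}f(\tau-s)\dd s$ lies in $\kappa G\cO$, is radial with zero mass, and solves $(\pt-\Lop)w=f$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the equation reads $w+A^{-1}\Delta^{-1}w=g$, where $g=\Omega^{-1}\pa^{-1}f$. On the nonradial part of $H$, the operator on the left is a self-adjoint compact perturbation of the identity. By \eqref{eq:coercive}, its kernel is spanned by the $\partial_jG$. Since $\av{g,\partial_jG}=-\int\xi_j\pa^{-1}f=0$, there is a unique solution with zero first moments. Its stream function solves $\Delta\psi+\psi/A=g$. Elliptic regularity gives $\psi\in\kappa\cO$, and so $w=g-\psi/A\in\kappa G\cO$.

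For (ii), we use Mehler's formula
\[
 e^{s\Lop}(GP)(\xi)=G(\xi)\int P\bigl(e^{-s/2}\xi+\sqrt{1-e^{-s}}\,y\bigr)G(y)\dd y.
\]
If $P\in\cO$ and $\int GP=0$, the integral and each of its derivatives are $O(e^{-s/2}\av\xi^C)$. The claim follows because $\kappa$ is increasing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We solve \eqref{eq:profile}, with $U=-\int w\,\partial_1\phi$, by formal power series in $h$ with leading terms $w_0=\vt_0=G$ and $\Phi_0=\phi_G$. We substitute $\nu=h^2$, $\eps=h\kappa$, $\log\eps=L+\log\kappa$, and the expansion in Lemma~\ref{lem:kernel}. When $\int w=1$ and $\int\xi w=0$, the term $\frac{\eps\log\eps}{4\pi}(\xi_1+\xi_1')$ of the kernel cancels between $\phi$ and $U\xi_1$. Every other $\log\kappa$ comes with a factor $\kappa^2$. Apart from these factors, the kernels $K_n$ are sums of polynomials times convolution kernels, and map $G\cO$ to $\cO$. By \eqref{eq:U}, $\Phi_n-\Delta^{-1}w_n$ therefore belongs to $\kappa\cO$ and involves only the $w_j$ with $j<n$.

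The nonradial parts of \eqref{eq:profile} are
\begin{equation}\label{eq:nonradial}
 \widehat{\Phi^\circ}\pa w-\widehat{w^\circ}\pa\Phi-\widehat{\vt^\circ}\pa(b\eps\xi_2)=N_1,\qquad
 \widehat{\Phi^\circ}\pa\vt-\widehat{\vt^\circ}\pa\Phi=N_2,
\end{equation}
where
\begin{align*}
 N_1&=\bigl(h^2(\pt-\mathcal A_0-2\eps\partial_1)w-\{\Phi^{\ne},w^{\ne}\}-\{b\eps\xi_2,\vt^{\ne}\}\bigr)^{\ne},\\
 N_2&=\bigl(h^2(\pt-\mathcal A_0)\vt-\{\Phi^{\ne},\vt^{\ne}\}\bigr)^{\ne}.
\end{align*}
For the radial parts, we use $\{f,g\}^\circ=\rho^{-1}\partial_\rho(f^{\ne}\pa g)^\circ$, and eliminate $\pa w$ and $\pa\vt$ by \eqref{eq:nonradial}. The terms without $N_1,N_2$ are angular derivatives and have zero mean. Given \eqref{eq:nonradial}, the radial equations are thus equivalent to
\begin{equation}\label{eq:radial}
 \begin{aligned}
 h^2\bigl((\pt-\mathcal A_0-2\eps\partial_1)w\bigr)^\circ&=\rho^{-1}\partial_\rho\bigl((\Phi^{\ne}N_1+b\eps\xi_2N_2)^\circ/\widehat{\Phi^\circ}\bigr),\\
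 h^2\bigl((\pt-\mathcal A_0)\vt\bigr)^\circ&=\rho^{-1}\partial_\rho\bigl((\Phi^{\ne}N_2)^\circ/\widehat{\Phi^\circ}\bigr).
 \end{aligned}
\end{equation}
Since $\Phi^{\ne}=O(h)$ and $N_j=O(h^2)$, these equations hold at order $h^2$.

Suppose that the terms of index less than $n$ are known. At order $h^n$, the first equation in \eqref{eq:nonradial} is $\Lambda w_n^{\ne}=f_n$ with a known $f_n\in\kappa G\cO$. Applying \eqref{eq:moment} to the series truncated at $n-1$, we get $\int\xi f_n=0$. Lemma~\ref{lem:inverse}(i) gives $w_n^{\ne}$, and hence $\Phi_n^{\ne}$. The second equation gives $\Omega\pa\vt_n^{\ne}$. At order $h^{n+2}$, the right-hand sides of \eqref{eq:radial} involve only nonradial terms of index at most $n$ and radial terms of index less than $n$. They have zero mass, since $\Phi^{\ne}$ and $\xi_2$ vanish at the origin. Lemma~\ref{lem:inverse}(ii) gives $w_n^\circ$ and $\vt_n^\circ$. The recursion is invariant under $(h,\xi)\mapsto(-h,-\xi)$ at fixed $L$, which proves the parity. In particular, $w_1$ and $\vt_1$ are determined by \eqref{eq:nonradial} at order $h$, where $L$ does not occur.

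We truncate at $n=20$. The omitted products are $O(h^{20}\eps|L|^C)$, and the remainder of the kernel is $O(\eps^{21}|\log\eps|)$, both with polynomial weights. The cutoffs act only where $G=O(\eps^\infty)$. This proves \eqref{eq:Phibar} and, after division by $\nu$, the bound on the errors.

By parity, the expansion of $U$ contains only odd powers of $h$. By \eqref{eq:K1} and \eqref{eq:U}, its first term is $\frac\eps{4\pi}$ times the mean of $\log\frac8{\eps|d|}-1+\frac{d_1^2}{|d|^2}$ for the density $(G*G)(d)=\frac1{8\pi}e^{-|d|^2/8}$. The mean of $\log|d|$ is $\frac12(\log8-\gamma_E)$. The part of $K_1$ containing $\log\eps$ contributes nothing at higher orders, since $\int w_n=0$. This gives \eqref{eq:Ubar}.
\end{proof}

We define
\begin{equation}\label{eq:Znu}
 Z^\nu(t)=\int_0^t\frac{U[\bar w]}a\dd t'.
\end{equation}

\subsection{The remainder equation}
From now until the end of Section~\ref{sec:energy}, we consider a solution satisfying the hypotheses of Proposition~\ref{prop:stability}. In \eqref{eq:variables} we use, in place of $Z^\nu$, the height $Z$ determined by
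\[
 U=-\int\chi w\,\partial_1\phi,\qquad Z(t_*)=Z^\nu(t_*).
\]
This is the differential equation $\mathrm dZ/\mathrm dt=\int\chi u_z\zeta\dd m$. On compact time intervals, its right-hand side is smooth, bounded, and Lipschitz in $Z$, so it has a global solution. With $\Phi$ as in \eqref{eq:Phi}, we set $\Phi^\inn=\phi_G+\chi(\Phi-\phi_G)$.

Let $(w^\inn,\vt^\inn)$ solve the inner system \eqref{eq:inner} with stream function $\Phi^\inn$ and data $(w_*,\vt_*)$. This is a linear parabolic system with smooth coefficients. By \eqref{eq:Garding}, its solution is continuous in $H$ and locally square integrable in $V$. It is smooth, and both masses are conserved. We put
\begin{gather*}
 w'=w^\inn-\bar w,\qquad\vt'=\vt^\inn-\bar\vt,\qquad\rr=\nu^8\eps+\eta,\\
 \lambda=U[w^\inn]-U[\bar w],\qquad\vp'=\Phi[w^\inn]-\bar\Phi=\chi\phi[w']+\lambda\chi\xi_1.
\end{gather*}
The function $\rr$ is nondecreasing, $w'$ and $\vt'$ have zero mass, and $\|w'\|_V+\|\vt'\|_V\lesssim\eta$ at $\tau_*$. We work on an interval starting at $\tau_*$, on which $t\le T_\nu$ and
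\begin{equation}\label{eq:bootstrap}
 \|w'\|+\|\vt'\|\le\nu^5.
\end{equation}

\begin{lemma}\label{lem:outer}
Under \eqref{eq:bootstrap}, with $\mathsf m=\int\chi\xi w'$, we have
\begin{gather}
 \|w'\|_{L^3}+\|\nabla\vp'\|_{L^\infty}\lesssim\nu^{4/3},\qquad|\lambda|\le o(1)\|w'\|,\label{eq:drift}\\
 \begin{gathered}
 \|w-\chi w^\inn\|_{L^1\cap L^3}+\|\vt-\chi\vt^\inn\|_{L^1}=O(\eps^\infty),\\
 \|\Phi^\inn-\Phi[w^\inn]\|_{C^1}+|U-U[w^\inn]|=O(\eps^\infty),
 \end{gathered}\label{eq:outer}\\
 |\mathsf m|+|\pt\mathsf m|\lesssim\rr.\label{eq:m}
\end{gather}
\end{lemma}
\begin{proof}
Let $y=\|w^\inn\|_{L^4}^4+\|\vt^\inn\|_{L^4}^4$. The stream function does not contribute to its derivative. The $L^2$ norms are bounded, so Nash's inequality $\|F^2\|_{L^2}^2\lesssim\|F\|_{L^2}^2\|\nabla(F^2)\|_{L^2}$ gives $\pt y\le C\nu^{-2}y-cy^2$. Hence $y\lesssim\nu^{-2}$, and
\[
 \|w'\|_{L^3}\le\|w'\|_{L^2}^{1/3}\|w'\|_{L^4}^{2/3}\lesssim\nu^{4/3}.
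\]
By Lemma~\ref{lem:kernel}, for $|\xi|,|\xi'|\le2\ell$ we have $|\nabla_\xi(\chi(\xi)K_\eps)|\lesssim1+|d|^{-1}$, and the kernel in \eqref{eq:U} is $O(\eps\ell^C(1+|d|^{-1}))$. This proves \eqref{eq:drift}.

Since $\nu^{-1}\lesssim\eps^{-2}$, the bound \eqref{eq:apriori} gives $\|w\|_{L^1\cap L^\infty}\lesssim\eps^{-C}$. Thus $\Phi$ is $O(\eps^{-C})$ in $C^1$ on $\{\rho\le2\ell\}$. By \eqref{eq:Garding} and \eqref{eq:bootstrap}, the integral of $\|w^\inn\|_V^2+\|\vt^\inn\|_V^2$ over a time interval of length at most one is $O(\eps^{-C})$. The pair $(w-\chi w^\inn,\vt-\chi\vt^\inn)$ solves the linear system \eqref{eq:profile}, with the given $\Phi$, and with source terms supported in $\{\ell\le\rho\le2\ell\}$. The sources are bounded by $C\eps^{-C}$ times $w^\inn$, $\vt^\inn$, and their gradients. Their $L^1$ norm in space and time on $[\tau'-1,\tau']$ is therefore at most $C\eps(\tau')e^{-\ell(\tau')^2/10}$. We sum these bounds, using that $\ell$ decreases, and apply the $L^1$ estimates for $\theta$ and $\mu$. This gives
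\[
 \|w-\chi w^\inn\|_{L^1}+\|\vt-\chi\vt^\inn\|_{L^1}\lesssim\nu^{-1}\bigl(e^{-\ell}+(1+\tau_+)e^{-\ell^2/10}\bigr).
\]
For $t\le T_\nu$ we have $\tau\le2\exp(\nu^{-\delta/2})\le2e^{C\ell}$, so the right-hand side is $O(\eps^\infty)$. This is the only place where the restriction $t\le T_\nu$ is used. Interpolation with the $L^4$ bounds gives the $L^3$ estimate. The last bound in Lemma~\ref{lem:kernel} then gives the second line of \eqref{eq:outer}.

Finally, we test the equation for $w^\inn$ against $\chi\xi_j$ and move all derivatives to the test function. The region $\rho\ge\ell$ contributes $O(\eps^\infty)$. By \eqref{eq:outer} and the computation leading to \eqref{eq:moment},
\[
 \pt\int\chi\xi_jw^\inn=c_j\int\chi\xi_jw^\inn+O(\eps^\infty).
\]
The integral $\int\chi\xi\bar w$ and its derivative are $O(\eps^\infty)$. Since $c_j\le-\frac13$ and $|\mathsf m(\tau_*)|\lesssim\eta$, we obtain \eqref{eq:m}.
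\end{proof}

By Theorem~\ref{thm:approx} and \eqref{eq:outer}, the remainders satisfy
\begin{equation}\label{eq:remainder}
 \begin{aligned}
 \pt w'&=(\mathcal A+2\eps\partial_1)w'+\nu^{-1}\bigl(\{\Phi^\inn,w'\}+\{\vp',\bar w\}+\{\Upsilon,\vt'\}\bigr)+\mathcal R_1,\\
 \pt\vt'&=\mathcal A\vt'+\nu^{-1}\bigl(\{\Phi^\inn,\vt'\}+\{\vp',\bar\vt\}\bigr)+\mathcal R_2,
 \end{aligned}
\end{equation}
with $\|\mathcal R_1\|+\|\mathcal R_2\|\lesssim\rr$. The quadratic terms are contained in the brackets with $\Phi^\inn$.

\section{Adapted variables}\label{sec:variables}
We use two classes of smooth functions of $(\tau,\xi)$. We write $F=O_c(\varsigma)$ if $F$ is supported in $\{\rho\le4\ell\}$ and each derivative of $F$, including $F$ itself, is $O(\varsigma\ell^C)$. We write $F=O_G(\varsigma)$ if each derivative is $O(\varsigma\ell^C\av\xi^CG^{3/4})$. The constants may depend on the order of the derivative, and only finitely many orders are used. A differential operator of order at most two with coefficients $O_c(\eps)$ has norm $o(1)$ from $V$ to $V'$. If its order is one, it has norm $o(1)$ from $V$ to $H$ and from $H$ to $V'$.

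\subsection{Circular streamlines and the Clebsch potential}
\begin{lemma}\label{lem:geometry}
There are an area-preserving diffeomorphism $\Psi=\mathrm{id}+O_c(\eps)$, a function $\mathsf c$, and radial functions $P,Q,\Theta$ with the following properties. We write $X=\{\mathsf c,\cdot\}$. First,
\begin{equation}\label{eq:sizes}
 P-\phi_G,\quad(\Upsilon\circ\Psi)^\circ,\quad\frac QG-1,\quad\frac\Theta G-1,\quad\mathsf c-\frac{b\eps\chi\xi_1}\Omega\quad\text{are all }O_c(h\eps).
\end{equation}
Second,
\begin{equation}\label{eq:background}
 XP=(\Upsilon\circ\Psi)^{\ne},\qquad\bar\vt\circ\Psi=\Theta+O_G(\nu\eps),\qquad
 \bar w\circ\Psi-X(\bar\vt\circ\Psi)=Q+O_G(\nu\eps).
\end{equation}
Third, under \eqref{eq:bootstrap}, $\|\nabla(\Phi^\inn\circ\Psi-P)\|_{L^\infty}=o(1)\nu$.
\end{lemma}
\begin{proof}
Let $Y=\chi(h\Phi_1+h^2\Phi_2)=O_c(\eps)$. Since $\Phi_1$ is odd, $Y^\circ=O_c(h\eps)$. Define
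\[
 S_1=\Omega^{-1}\pa^{-1}Y^{\ne}=O_c(\eps),\qquad S_2=\Omega^{-1}\pa^{-1}\{S_1,Y-\tfrac12Y^{\ne}\}^{\ne}=O_c(\eps^2).
\]
Let $\Psi$ be the time-one map of the vector field $\{S_1+S_2,\cdot\}$, at fixed $\tau$. Since $\{S_j,\phi_G\}=-\Omega\pa S_j$, Taylor's formula along the flow gives
\[
 (\phi_G+Y)\circ\Psi=P+O_c(\eps^3),\qquad P=\phi_G+Y^\circ+\{S_1,Y-\tfrac12Y^{\ne}\}^\circ.
\]
The third assertion follows from \eqref{eq:Phibar}, \eqref{eq:drift}, and \eqref{eq:outer}. We set $\mathsf c=-\widehat P^{-1}\pa^{-1}(\Upsilon\circ\Psi)^{\ne}$. Then $XP=(\Upsilon\circ\Psi)^{\ne}$. The bounds on $\mathsf c$ and $(\Upsilon\circ\Psi)^\circ$ follow from $\Upsilon\circ\Psi=\Upsilon+O_c(\eps^2)$ and $\pa^{-1}\xi_2=-\xi_1$.

The formal equations up to order $h^2$ contain no viscous term, because $(\pt-\Lop)G=0$. Hence $\{\phi_G+Y,\bar\vt\}$ and $\{\phi_G+Y,\bar w\}+\{\Upsilon,\bar\vt\}$ are $O_G(\nu\eps)$. The map $\Psi$ preserves brackets. For the rest of the proof, let $\bar w,\bar\vt,\Upsilon$ denote the compositions with $\Psi$. Then
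\[
 \{P,\bar\vt\}=O_G(\nu\eps),\qquad\{P,\bar w\}+\{\Upsilon,\bar\vt\}=O_G(\nu\eps).
\]
The first relation gives $\bar\vt^{\ne}=O_G(\nu\eps)$. For $\bar q=\bar w-X\bar\vt$, the Jacobi identity gives
\[
 \{P,\bar q\}=\{P,\bar w\}+\{\Upsilon,\bar\vt\}-\{\Upsilon^\circ,\bar\vt^{\ne}\}-X\{P,\bar\vt\}=O_G(\nu\eps),
\]
so that $\bar q^{\ne}=O_G(\nu\eps)$. We take $\Theta=G+\chi(\bar\vt^\circ-G)$ and $Q=G+\chi(\bar q^\circ-G)$, and obtain \eqref{eq:background}. The first-order terms in $\bar\vt$ and $\bar q$ are $h\vt_1$, $hw_1$, $\{S_1,G\}$, and $XG$. They all have zero angular mean, which proves the bounds on $Q$ and $\Theta$.
\end{proof}

By \eqref{eq:W} and \eqref{eq:sizes},
\begin{equation}\label{eq:X}
 \|\av\xi^2X\psi\|_\dagger\lesssim h\|\psi\|_W.
\end{equation}
This bound contains no power of $\ell$. We define the new unknowns and the dissipation by
\begin{gather*}
 f=w'\circ\Psi,\qquad g=\vt'\circ\Psi,\qquad\vp=\vp'\circ\Psi,\qquad q=f-Xg,\qquad\sigma=g-q,\\
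 \cD=\|q\|_V^2+\|\sigma\|_V^2.
\end{gather*}
The functions $f,g,q,\sigma$ have zero mass. Composition with $\Psi$ changes the norms of $H$ and $V$ by bounded factors. Moreover,
\begin{equation}\label{eq:fg}
 \|f\|+\|g\|_V\lesssim\sqrt{\cD},\qquad\|f-q\|\le o(1)\sqrt{\cD},\qquad
 \Bigl|\int\xi q\Bigr|\le o(1)(\|q\|+\|\sigma\|)+C\rr.
\end{equation}
For the last bound, we write $\mathsf m=\int((\chi\xi)\circ\Psi)(q+Xg)$, integrate by parts in the term with $X$, and use \eqref{eq:m}.

\subsection{Stream-function bounds}
We have $\vp=\cK f+\lambda\,(\chi\xi_1)\circ\Psi$, where $\cK$ is the operator with the symmetric kernel
\[
 k(\xi,\xi')=\chi(\Psi\xi)\,K_\eps(\Psi\xi,\Psi\xi')\,\chi(\Psi\xi').
\]

\begin{lemma}\label{lem:stream}
Under \eqref{eq:bootstrap},
\begin{gather}
 \|\vp-\Delta^{-1}q\|_W\le o(1)\sqrt{\cD},\qquad\Bigl|\int f\,(\pt\cK)f\Bigr|\le o(1)\cD,\label{eq:stream}\\
 \Bigl|\int f\cK f-\int q\,\Delta^{-1}q\Bigr|\le o(1)\bigl(\|q\|^2+\|\sigma\|^2\bigr).\label{eq:kinetic}
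\end{gather}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:kernel} and $\Psi=\mathrm{id}+O_c(\eps)$,
\[
 \Bigl|k-\frac{\log|d|}{2\pi}\Bigr|+|\pt k|\lesssim(1+|d|^{-1})\Bigl(\eps\ell^C+(\av\xi+\av{\xi'})\mathbf 1_{\max(|\xi|,|\xi'|)\ge\ell/2}\Bigr).
\]
This proves the second bound in \eqref{eq:stream}. The function $\phi[F]$ solves the elliptic equation in Lemma~\ref{lem:profile} with source $\chi F$. Interior regularity therefore gives $\|\cK F\|_{H^2(\R^2)}\lesssim\ell^C\|F\|_{L^2}$.

It follows that on $\{\rho\le\ell/2\}$, both $\cK F-\Delta^{-1}F$ and its Laplacian have $L^2$ norm $O(\eps\ell^C\|F\|)$. Interior regularity gives the same bound in $H^2(\{\rho\le\ell/4\})$. Outside this disc, the weight $e^{-\rho}$ is $O(\eps^\infty)$. Thus $\|\cK F-\Delta^{-1}F\|_W\le o(1)\|F\|$. Together with \eqref{eq:drift} and \eqref{eq:fg}, this gives the first bound in \eqref{eq:stream}.

By symmetry and interpolation, $\cK$ has norm $O(\ell^C)$ from $H^{-1}(\R^2)$ to $H^1(\R^2)$. Since $\|Xg\|_{H^{-1}}\lesssim\eps\ell^C\|g\|$ and
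\[
 \int f\cK f-\int q\cK q=\int Xg\,\cK(2q+Xg),
\]
we obtain \eqref{eq:kinetic}.
\end{proof}

\subsection{The transformed system}
We set $\upsilon=\rho^{-1}\partial_\rho(\Upsilon\circ\Psi)^\circ=O_c(h\eps)$, and define the adapted weight and the test function by
\begin{equation}\label{eq:weight}
 \tilde A=-\frac{\widehat P+\upsilon}{\widehat Q}=A\bigl(1+O_c(h\eps)\bigr),\qquad\mathsf p=\tilde Aq+\vp-X\vp.
\end{equation}
We also separate the contribution of $q^\circ$ to $X\vp$:
\[
 \Xi_0=X\Delta^{-1}q^\circ,\qquad\Xi_1=X\vp-\Xi_0,\qquad\sigma^\sharp=\sigma+\Xi_0/A.
\]
The function $\Xi_0$ has zero angular mean, so $\int\sigma^\sharp=0$. By \eqref{eq:X} and \eqref{eq:stream},
\begin{equation}\label{eq:Xi}
 \begin{gathered}
 \|\mathsf p-Aq-\Delta^{-1}q\|_\dagger\le o(1)\sqrt{\cD},\qquad\|\av\xi^2\Xi_0\|_\dagger\lesssim h\|q\|,\\
 \|\av\xi^2\Xi_1\|_\dagger\lesssim h\bigl(\|q^{\ne}\|+o(1)\sqrt{\cD}\bigr).
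 \end{gathered}
\end{equation}
We call $F$ \emph{negligible} if $\|F\|_{V'}\le o(1)\sqrt{\cD}+C\rr$.

\begin{proposition}\label{prop:system}
Under \eqref{eq:bootstrap}, the following equations hold up to negligible terms:
\begin{align}
 \pt q&=\Lop q+\nu^{-1}\pa(-\widehat Q\,\mathsf p+\upsilon\sigma),\label{eq:q}\\
 \pt\sigma&=\Lop\sigma+\nu^{-1}\pa(\Omega\sigma^\sharp+\Omega\,\Xi_1/A+N_0),\label{eq:sigma}
\end{align}
where $\|\av\xi^2N_0\|_V\le o(1)h\sqrt{\cD}$. The terms $\pt\Xi_0/A$ and $\nu\pt q-\Lambda q$ are negligible. Finally,
\begin{equation}\label{eq:crude}
 \pt\|f\|^2\lesssim\nu^{-1}\cD+\rr^2.
\end{equation}
\end{proposition}
\begin{proof}
We compose \eqref{eq:remainder} with $\Psi$, and again write $\bar w,\bar\vt,\Upsilon$ for the compositions. This gives
\begin{equation}\label{eq:fgsystem}
 \begin{aligned}
 \pt f&=(\Lop+\mathcal B)f+\nu^{-1}\bigl(\{P,f\}+\{\vp,\bar w\}+\{\Upsilon,g\}\bigr)+F_1,\\
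 \pt g&=(\Lop+\mathcal B)g+\nu^{-1}\bigl(\{P,g\}+\{\vp,\bar\vt\}\bigr)+F_2.
 \end{aligned}
\end{equation}
The operator $\mathcal B$ is the same in both equations. It has order two and coefficients $O_c(\eps)$. The terms $F_1,F_2$ collect $\mathcal R_1$, $\mathcal R_2$, $2\eps\partial_1w'$, and the transport by $\nu^{-1}(\Phi^\inn\circ\Psi-P)$. The drifts involved are divergence free and $o(1)$ in $L^\infty$. Hence
\[
 \|F_1\|_{V'}\le o(1)\|f\|+C\rr,\qquad\|F_2\|\le o(1)\|g\|_V+C\rr.
\]
Testing the first equation against $Af$, and using \eqref{eq:passive} and $\av{f,\{P,f\}}=0$, we obtain \eqref{eq:crude}.

We now apply $X$ to the second equation and subtract the result from the first. The commutator $[\Lop+\mathcal B-\pt,X]$ has order two and coefficients $O_c(\eps)$. It produces a negligible term, as does $F_1-XF_2$. By the Jacobi identity and $XP=\Upsilon^{\ne}$, the terms with the factor $\nu^{-1}$ add up to
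\[
 \{P,q\}+\{\Upsilon^\circ,g\}+\{\vp,\bar w-X\bar\vt\}-\{X\vp,\bar\vt\}.
\]
We have $\bar w-X\bar\vt-Q=O_G(\nu\eps)$ and $\bar\vt-Q=O_G(h\eps)$. Replacing the second entries of the last two brackets by $Q$ thus causes an error $O(\nu\eps\ell^C\|\vp\|_W)$ in $H$, which is negligible after division by $\nu$. Since $g=q+\sigma$, what remains is
\[
 \pa\bigl(\widehat Pq+\upsilon g-\widehat Q(\vp-X\vp)\bigr)=\pa(-\widehat Q\,\mathsf p+\upsilon\sigma).
\]
This proves \eqref{eq:q}. In the same way, the singular terms in the equation for $g$ reduce to $\pa(\widehat Pg-\widehat\Theta\vp)$. We subtract, use $\widehat G=-\Omega/A$, and obtain \eqref{eq:sigma} with
\[
 N_0=(\widehat P-\Omega)\sigma-\upsilon g-(\widehat\Theta-\widehat Q)\vp-(\widehat Q-\widehat G)X\vp.
\]
By \eqref{eq:sizes}, $\|\av\xi^2N_0\|_V\lesssim h\eps\ell^C\sqrt{\cD}$.

Since $\|\pa F\|_{V'}\lesssim\|\av\xi F\|$, it follows from \eqref{eq:q}, \eqref{eq:sizes}, and \eqref{eq:Xi} that $\nu\pt q-\Lambda q$ is negligible. The singular term in \eqref{eq:q} has zero angular mean, so $\|\pt q^\circ\|_{V'}\lesssim\sqrt{\cD}+\rr$. For $e\in V$,
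\[
 \int e\,\pt\Xi_0=\int e\,\{\pt\mathsf c,\Delta^{-1}q^\circ\}-\int\pt q^\circ\,\Delta^{-1}Xe,
\]
and $\|\Delta^{-1}Xe\|_\dagger\lesssim\|Xe\|\le o(1)\|e\|_V$. Hence $\pt\Xi_0/A$ is negligible.
\end{proof}

\section{The weighted energy estimate}\label{sec:energy}
With $M$ from Lemma~\ref{lem:M}, we define
\[
 \cE_1=\frac12\av{(1+M)\sigma^\sharp,\sigma^\sharp},\qquad
 \cE_2=\frac12\int\tilde Aq^2+\frac12\int f\cK f+\int\Xi_0\sigma.
\]
The total energy is
\begin{equation}\label{eq:energy}
 \cE=\cE_1+\cE_2+C_1\nu\mathcal Q(q)+\nu^2\|f\|^2,
\end{equation}
where $\mathcal Q$ is given by Lemma~\ref{lem:average}. The constants $C_1$ and $\eta_0$ will depend only on $b$.

\begin{proposition}\label{prop:energy}
Under \eqref{eq:bootstrap}, for sufficiently small $\nu$,
\begin{gather}
 c\bigl(\|q\|^2+\|\sigma\|^2+\nu^2\|f\|^2\bigr)-C\rr^2\le\cE\le C\bigl(\|q\|^2+\|\sigma\|^2+\nu^2\|f\|^2\bigr),\label{eq:equivalence}\\
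 \pt\cE+c\cD\le C\rr^2.\label{eq:decay}
\end{gather}
\end{proposition}

In the proof, $\cN$ stands for any quantity with $|\cN|\le o(1)\cD+C\rr\sqrt{\cD}+C\rr^2$. By \eqref{eq:fg}, $|\int\xi q|^2=\cN$.

\subsection{The passive component}
\begin{lemma}\label{lem:E1}
We have $\pt\cE_1\le-c\|\sigma\|_V^2-\frac1{2\nu}[\sigma^\sharp]^2+C\|q^{\ne}\|^2+\cN$.
\end{lemma}
\begin{proof}
By \eqref{eq:Xi} and Proposition~\ref{prop:system}, $(\pt-\Lop)(\Xi_0/A)$ is negligible. Up to negligible terms, we therefore have
\[
 \pt\sigma^\sharp=\Lop\sigma^\sharp+\nu^{-1}\Omega\pa\sigma^\sharp+\nu^{-1}\pa N,\qquad N=\Omega\,\Xi_1/A+N_0.
\]
We take the scalar product with $(1+M)\sigma^\sharp$. Lemma~\ref{lem:M} gives
\[
 \pt\cE_1\le-c\|\sigma^\sharp\|_V^2-\nu^{-1}[\sigma^\sharp]^2+C\nu^{-1}[\sigma^\sharp]\,\|\av\xi^2N\|_V+\cN.
\]
By \eqref{eq:Xi}, $\nu^{-1}\|\av\xi^2N\|_V^2\le C\|q^{\ne}\|^2+o(1)\cD$ and $\|\sigma^\sharp-\sigma\|_V\lesssim h\|q\|$. We conclude by Young's inequality.
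\end{proof}

\subsection{The Arnold energy}
\begin{lemma}\label{lem:E2}
We have $\pt\cE_2\le-c\|q\|_V^2+\frac1{2\nu}[\sigma^\sharp]^2+C\|q^{\ne}\|^2+\cN$.
\end{lemma}
\begin{proof}
We test \eqref{eq:q} against $\mathsf p$. The most singular term vanishes, because $\widehat Q$ is radial and so $\int\mathsf p\,\pa(\widehat Q\,\mathsf p)=0$. By \eqref{eq:Xi} and \eqref{eq:coercive},
\[
 \int\mathsf p\,\Lop q=J(q,\Lop q)+\cN\le-c\|q\|_V^2+\cN.
\]
In the remaining term, we write $\sigma=\sigma^\sharp-\Xi_0/A$ and use $\|\av\xi^2\upsilon\mathsf p\|_\dagger\le o(1)h\sqrt{\cD}$. Then \eqref{eq:M2} and \eqref{eq:Xi} give
\[
 \nu^{-1}\Bigl|\int\upsilon\mathsf p\,\pa\sigma\Bigr|\le o(1)h^{-1}\sqrt{\cD}\,\bigl([\sigma^\sharp]+h\|q\|\bigr).
\]
Consequently,
\begin{equation}\label{eq:test}
 \int\mathsf p\,\pt q\le-c\|q\|_V^2+\frac1{4\nu}[\sigma^\sharp]^2+\cN.
\end{equation}

It remains to identify the left-hand side. Differentiating $f=(1+X)q+X\sigma$ gives
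\[
 (1+X)\pt q=\pt f-X\pt\sigma-\{\pt\mathsf c,g\}.
\]
Since $X$ is skew-symmetric in $L^2$ and $\pt\tilde A=A\,O_c(h\eps)$, we find
\begin{equation}\label{eq:identity}
 \int\mathsf p\,\pt q=\frac12\pt\int\tilde Aq^2+\int\vp\,\pt f+\int\Xi_0\,\pt\sigma+\int\Xi_1\,\pt\sigma+\cN.
\end{equation}
By \eqref{eq:stream}, $\int\cK f\,\pt f=\frac12\pt\int f\cK f+\cN$. The other part of $\vp$ contributes
\[
 \lambda\int\bigl((\chi\xi_1)\circ\Psi\bigr)\pt f=\lambda\Bigl(\pt\mathsf m_1-\int f\,\pt\bigl((\chi\xi_1)\circ\Psi\bigr)\Bigr)=\cN,
\]
by \eqref{eq:drift} and \eqref{eq:m}. Since $\pt\Xi_0/A$ is negligible, $\int\Xi_0\,\pt\sigma=\pt\int\Xi_0\sigma+\cN$.

In the last integral of \eqref{eq:identity}, we substitute \eqref{eq:sigma}. We have $\int\Xi_1\pa(\Omega\,\Xi_1/A)=0$. By \eqref{eq:Xi}, the term $\Lop\sigma$, the term with $N_0$, and the negligible terms contribute $\cN$. Thus \eqref{eq:M2} gives
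\[
 \Bigl|\int\Xi_1\,\pt\sigma\Bigr|\le C\nu^{-1}[\sigma^\sharp]\,\|\av\xi^2\Xi_1\|_\dagger+\cN\le\frac1{4\nu}[\sigma^\sharp]^2+C\|q^{\ne}\|^2+\cN.
\]
The lemma follows from \eqref{eq:test} and \eqref{eq:identity}.
\end{proof}

\subsection{Proof of the energy estimate}
\begin{proof}[Proof of Proposition~\ref{prop:energy}]
Adding Lemmas~\ref{lem:E1} and \ref{lem:E2}, we find $c_1,C_1>0$ such that
\[
 \pt(\cE_1+\cE_2)\le-c_1\cD+C_1\|q^{\ne}\|^2+\cN.
\]
We use this $C_1$ in \eqref{eq:energy}, and take $\eta_0=c_1/(2C_1)$ in Lemma~\ref{lem:average}. Since $\nu\pt q-\Lambda q$ is negligible,
\[
 \pt\bigl(\nu\mathcal Q(q)\bigr)=\mathcal Q'(q)\Lambda q+\cN\le-\|q^{\ne}\|^2+\eta_0\cD+\cN.
\]
By \eqref{eq:crude}, $\nu^2\pt\|f\|^2\le\cN$. Hence $\pt\cE\le-\frac12c_1\cD+\cN$, which gives \eqref{eq:decay} for small $\nu$.

By \eqref{eq:kinetic}, \eqref{eq:weight}, and \eqref{eq:Xi},
\[
 \cE=\tfrac12\av{(1+M)\sigma,\sigma}+\tfrac12J(q,q)+\nu^2\|f\|^2+o(1)\bigl(\|q\|^2+\|\sigma\|^2\bigr).
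\]
Now \eqref{eq:equivalence} follows from \eqref{eq:coercive} and \eqref{eq:fg}.
\end{proof}

\section{Proof of the main theorems}
\begin{proof}[Proof of Proposition~\ref{prop:stability}]
The function \eqref{eq:Znu} satisfies \eqref{eq:speed} by \eqref{eq:Ubar}, since $\eps/a=1/R$. At $\tau_*$, the inequality \eqref{eq:bootstrap} is strict and $\cE\lesssim\eta^2$. Consider the largest interval on which \eqref{eq:bootstrap} holds and $t\le T_\nu$. There we have $\cE\lesssim\cD$ by \eqref{eq:fg} and \eqref{eq:equivalence}, and so $\pt\cE+c\cE\le C\rr^2$. Since $\rr$ is nondecreasing, $\cE\lesssim\rr^2$. Using \eqref{eq:equivalence} again, we get
\begin{equation}\label{eq:closed}
 \|w'\|+\|\vt'\|\lesssim\nu^{-1}\rr\lesssim\nu^7.
\end{equation}
This improves \eqref{eq:bootstrap}. By continuity, \eqref{eq:closed} holds up to $T_\nu$.

By Theorem~\ref{thm:approx}, $\bar w-G$ and $\bar\vt-G$ are $O(\eps)$ in $L^1\cap L^3$. Together with \eqref{eq:closed}, \eqref{eq:drift}, and \eqref{eq:outer}, this proves \eqref{eq:stability} for the profiles centered at $Z$. To pass to $Z^\nu$, we note that
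\[
 |\pt(Z-Z^\nu)|=\frac a\nu\,|U-U[\bar w]|\lesssim\nu^{-2}a\,\rr.
\]
Since $\pt\log a\ge\frac13$, it follows that $|Z-Z^\nu|/a\lesssim\nu^{-2}\rr$. A translation of $G$ by this amount changes it by $O(\nu^6\eps+\nu^{-2}\eta)$ in $L^1$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider any filament solution. We apply Lemma~\ref{lem:initial} and Proposition~\ref{prop:stability}, and let $t_*\to0$. This gives
\begin{equation}\label{eq:final}
 \|w-G\|_{L^1}+\|\vt-G\|_{L^1}\lesssim\eps,\qquad0<t\le T_\nu.
\end{equation}
With $y=(r-R)/a$ we have $\xi_1=y+\frac12\eps y^2$. Hence the measures $G(\xi)\dd\xi$ and $\mathsf g\dd r\dd z$ differ by $O(\eps)$ in total variation, and \eqref{eq:main} follows.

It remains to construct a filament solution. For small $t_*>0$, prescribe $w=\vt=\chi G$ at time $t_*$, with $Z=Z^\nu$. The vorticity and temperature are then smooth and compactly supported away from the axis. By the global regularity theorem of Hmidi and Rousset \cite{HR10} for axisymmetric data without swirl, there is a solution in $C([t_*,\infty);H^k)$ for all $k$. It satisfies \eqref{eq:apriori}, by the maximum principle for $t\le2t_*$ and by \eqref{eq:Nash} afterwards. Proposition~\ref{prop:stability} applies with $w_*=\vt_*=G$ and $\eta=\eps(t_*)$.

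In the rest of the proof, constants may depend on $\nu$ but not on $t_*$. Let
\[
 I=\int_{\R^3}(1+r^2+z^2)(|\theta|+|\mu|).
\]
Feng and \v Sver\'ak \cite{FS15} prove that $\|u\|_{L^\infty}\le C\|r^2\zeta\|_{L^1}^{1/4}\|\zeta\|_{L^1}^{1/4}\|\zeta\|_{L^\infty}^{1/2}$, with norms on $\R^3$. Using \eqref{eq:mu} and \eqref{eq:apriori}, we deduce
\[
 \frac{\mathrm dI}{\mathrm dt}\le C\bigl(1+\|u\|_{L^\infty}I^{1/2}\bigr)\le C\bigl(1+t^{-3/4}I^{3/4}\bigr).
\]
So $I$ is bounded on bounded time intervals. On compact subintervals of $(0,\infty)$, it follows that $\omega$ and $\theta$ are bounded in $L^1\cap L^2(\R^3)$, and that $u$ is bounded in $H^1\cap L^\infty$. By parabolic smoothing, all Sobolev norms are bounded there. Along a sequence $t_*\to0$, the solutions converge locally smoothly, and $\zeta,\theta$ converge in $L^1$.

The limit solves \eqref{eq:B}, belongs to $C((0,\infty);H^k)$ for all $k$, and satisfies \eqref{eq:final} and $\|w\|_{L^3}\le C$. The estimate \eqref{eq:final} implies \eqref{eq:data} and the $L^1$ bound in \eqref{eq:class}. For small $t$ we have $\|\omega\|_{L^1(\mathrm dr\mathrm dz)}\le C$ and $\|\omega\|_{L^3(D_{3/4})}\le Ca^{-4/3}$. We use \eqref{eq:Green} and split the Biot--Savart integral at $|x-x'|=a$, which gives $\|u\|_{L^\infty(D_{1/2})}\le C/a$. Thus the limit is a filament solution.
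\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
The bound \eqref{eq:speed} is part of Proposition~\ref{prop:stability}. We divide it by $\mathrm dR/\mathrm dt=b/R$ and substitute the expression for $\eps$ from \eqref{eq:Ra}. This gives \eqref{eq:cone}.
\end{proof}

\end{document}
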